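\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem*{lem*}{Lemma}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\bo}{\mathfrak b}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\W}{\mathbb W}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Curved analogs of standard invariant operators}
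\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real or complex semisimple Lie group and $P$ a parabolic
subgroup. We show that every standard invariant differential operator on
$G/P$ extends to a strongly invariant operator on all Cartan geometries of
type $(G,P)$. The Bernstein--Gelfand--Gelfand sequences give this for
regular integral infinitesimal character. Here the infinitesimal character
is arbitrary, and for Borel subgroups the result covers all invariant
operators between completely reducible bundles.

We also give an obstruction for non--standard operators on
$|1|$--graded geometries. It shows that the long operators of even
dimensional conformal geometry have no curved analogs, apart from the
critical power of the Laplacian. This completes the list of conformally
invariant operators which admit curved analogs.
\end{abstract}

\maketitle

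\section{Introduction}\label{1}

Invariant differential operators on a generalized flag manifold $G/P$ are
dual to homomorphisms of generalized Verma modules. Those which descend from
homomorphisms of ordinary Verma modules are called \emph{standard}. A basic
question on parabolic geometries is which invariant operators extend from
$G/P$ to its curved versions. \v Cap, Slov\'ak and Sou\v cek \cite{CSS}
constructed such extensions for the operators in the
Bernstein--Gelfand--Gelfand (BGG) resolutions, and hence for the standard
operators of regular integral infinitesimal character. Their extensions are
\emph{strongly invariant}, that is, induced by homomorphisms on
semi--holonomic jet modules.

We remove both conditions on the infinitesimal character. Theorem
\ref{main} says that \emph{for every pair $(G,P)$, every standard operator
has a strongly invariant curved analog}. No condition on the Cartan
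connection is needed. If $P$ is a Borel subgroup, then all invariant
operators between completely reducible bundles are standard, so the question
is completely answered in this case.

The word ``standard'' cannot be omitted. Graham \cite{Gr} in the first case,
and Gover and Hirachi \cite{GH} in general, proved that the power $\Delta^k$
of the Laplacian has no conformally invariant curved analog in even dimension
$n<2k$. These powers belong to the family of \emph{long operators}, which
join the two ends of the BGG resolution of a representation $\V$. Eastwood
and Slov\'ak \cite{ES} had found curved analogs of all conformally invariant
operators outside this family, and the long operator $\Delta^{n/2}$ of the
trivial representation has one by \cite{GJMS}. In the introduction of
\cite{GH} it is suggested that no other long operator does. We prove this in
Theorem \ref{conf}. It is a special case of Theorem \ref{non}, which
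applies to the simple $|1|$--graded geometries: \emph{if $\V$ is
non--trivial, then the first BGG operator is the only operator of positive
order from the initial bundle of the resolution to an irreducible bundle
which has a curved analog}.

Several general constructions have appeared since \cite{CSS}. Calderbank and
Diemer \cite{CD} simplified the BGG sequences and equipped them with
products. The curved Casimir operators of \cite{CS1} yield invariant
operators at other weights, subject to conditions on eigenvalues which have
to be checked in each case. The closest result to our existence theorem is
the construction of relative BGG sequences by \v Cap and Sou\v cek
\cite{CS2}. It reaches the singular and non--integral weights that come from
representations of an intermediate parabolic subgroup. For particular
structures much more is known, mostly through the curved translation
principle of \cite{ER}. See \cite{ES} for conformal structures, \cite{GG}
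for CR structures, and the survey \cite{SS}.

The main difficulty lies in the non--integral weights, for which there is in
general no twisted de~Rham sequence of finite rank to start from. We use the
Bethe ansatz instead. The Bethe vectors of \cite{SV,RV} are annihilated by
the positive root vectors for reasons which involve no relation among the
negative ones, so they survive in the curved setting. To solve the Bethe
equations we use the link to the flag variety of the Langlands dual group
found by Mukhin and Varchenko \cite{MV1,MV2} and Frenkel \cite{Fr}. Our
contribution at this point is a general position argument, which gives a
non--degenerate solution for each reflection.

The paper is organized as follows. Section \ref{2} fixes the setting. Section
\ref{3} treats semi--holonomic Verma modules and a translation principle for
them. The existence theorem is proved in Section \ref{4} and the
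non--existence theorem in Section \ref{5}. Examples are in Section \ref{6},
and the appendix contains the known computation with Bethe vectors. We do not
decide the existence question for all non--standard operators on all
geometries. For general $(G,P)$ not even the list of these operators is
known, cf.\ \cite{Ku}.

\section{Parabolic geometries and invariant operators}\label{2}

\subsection{}\label{2.1}
We follow the conventions of \cite[Section 2]{CSS}. Thus
$\g=\g_-\oplus\g_0\oplus\p_+$ is a real or complex $|k|$--graded semisimple
Lie algebra, $\p=\g_0\oplus\p_+$, and $G$ is a Lie group with Lie algebra
$\g$, possibly disconnected. The subgroups $G_0\subset P\subset G$ preserve
the grading and the associated filtration, respectively, and $P=G_0\ltimes
P_+$. A \emph{parabolic geometry} of type $(G,P)$ is a principal $P$--bundle
with a Cartan connection $\om$. In the complex case all objects are
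holomorphic.

Representations $\E,\F,\V,\W$ are finite dimensional, and $E,F,\dots$ are the
associated bundles. Put $M_\p(\W)=\U(\g)\otimes_{\U(\p)}\W$. The invariant
differential operators $\Ga(E)\to\Ga(F)$ on $G/P$ correspond bijectively to
the elements of $\Hom_P(\F^*,M_\p(\E^*))$, see \cite[Appendix A]{CSS}. A
\emph{curved analog} of such an operator is a natural operator on parabolic
geometries which restricts to it on $G/P$.

\subsection{Verma modules}\label{2.2}
Whenever we speak of roots and weights, $\g$ and its modules are
complexified. Fix a Cartan subalgebra $\h\subset\g_0$ and a Borel subalgebra
$\bo$ with $\h\subset\bo\subset\p$. We write $\al_i$ for the simple roots,
$e_i,f_i$ for the Chevalley generators, $\om_i$ for the fundamental weights,
$\rho$ for their sum, and $W$ for the Weyl group. A weight vector is
\emph{singular} if all $e_i$ annihilate it.

For $\La\in\h^*$ let $M(\La)$ be the Verma module of highest weight
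$\La-\rho$, and let $L(\La)$ be its simple quotient. If $\La-\rho$ is
dominant integral for $\g_0$, the generalized Verma module $M_\p(\La)$ is a
quotient of $M(\La)$. Two Verma modules have the same infinitesimal character
if and only if their parameters are conjugate under $W$.

We need the theorems of Verma and Bernstein--Gelfand--Gelfand, see
\cite[4.2, 4.6, 5.1]{Hu}. A nonzero homomorphism between two Verma modules is
injective and unique up to scale. There is an inclusion
\begin{equation}\label{incl}
M(s_\be\La)\to M(\La)\qquad\text{whenever }\be>0\text{ and }
\pr\La{\be^\vee}\in\Z_{>0},
\end{equation}
and every nonzero homomorphism is a multiple of a composition of such
inclusions.

\subsection{Definition}\label{2.3}
A homomorphism $M_\p(\La')\to M_\p(\La)$ is \emph{standard} if it is induced
by a homomorphism $M(\La')\to M(\La)$, cf.\ \cite{Le}. Let $\E$ and $\F$ be
completely reducible $P$--modules. After complexification they split into
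irreducible $\g_0$--modules. An invariant operator $\Ga(E)\to\Ga(F)$ is
\emph{standard} if the corresponding homomorphism $M_\p(\F^*)\to M_\p(\E^*)$
is a sum of standard homomorphisms between the resulting summands.

\section{Semi--holonomic Verma modules and translation}\label{3}

\subsection{}\label{3.1}
Let $\bar\U_\p$ be the quotient of the tensor algebra $T(\g)$ by the
relations $XY-YX=[X,Y]$ for $X\in\p$ and $Y\in\g$. These relations hold for
the constant vector fields $\om^{-1}(X)$ of any Cartan connection, since the
curvature is horizontal. As in the Poincar\'e--Birkhoff--Witt theorem,
multiplication $T(\g_-)\otimes\U(\p)\to\bar\U_\p$ is bijective. Hence the
\emph{semi--holonomic Verma module}
$$
\bar M_\p(\W)=\bar\U_\p\otimes_{\U(\p)}\W\cong T(\g_-)\otimes\W
$$
depends exactly on $\W$. There is a natural surjection $\pi:\bar
M_\p(\W)\to M_\p(\W)$.

The elements of tensor degree at most $r$ in $\bar M_\p(\E^*)$ form the dual
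of the $r$--th semi--holonomic jet module of $\E$. So each
$\bar\varphi\in\Hom_P(\F^*,\bar M_\p(\E^*))$ defines a strongly invariant
operator in the sense of \cite[3.5]{CSS}, and this is a curved analog of the
operator given by $\pi\circ\bar\varphi$. For these facts see \cite{ES} and
\cite[Appendix]{CD}. We say that $\varphi:M_\p(\W')\to M_\p(\W)$
\emph{lifts} if there is a $\bar\U_\p$--homomorphism $\bar\varphi:\bar
M_\p(\W')\to\bar M_\p(\W)$ with $\pi\circ\bar\varphi=\varphi\circ\pi$. A
composition of homomorphisms which lift also lifts.

The defining relations are Lie relations, so $\bar\U_\p$--modules can be
tensored. For a $\g$--module $\V$, the homomorphism $\bar
M_\p(\W\otimes\V)\to\bar M_\p(\W)\otimes\V$ which is the identity on
$\W\otimes\V$ is triangular with respect to the tensor degree. It is
therefore an isomorphism, and it is compatible with $\pi$.

For $\p=\bo$ we omit the subscript, and we write $\bar M(\La)$ for the module
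covering $M(\La)$. The inclusion \eqref{incl} lifts if and only if $\bar
M(\La)$ contains a singular vector of weight $s_\be\La-\rho$ with nonzero
image in $M(\La)$.

The next lemma extends the use of the curved Casimir operator in \cite{CS1}
to the whole center of $\U(\g)$.

\begin{lem}\label{proj}
Let $\V$ be a $\g$--module and $\nu$ a weight of $\V$ of multiplicity one.
Suppose that $\La+\nu'\notin W(\La+\nu)$ for all other weights $\nu'$ of
$\V$. Then $M(\La+\nu)$ is the summand of $M(\La)\otimes\V$ with the
infinitesimal character of $\La+\nu$, and both its inclusion and the
projection onto it lift.
\end{lem}
\begin{proof}
Choose $z$ in the center of $\U(\g)$ whose eigenvalue on $M(\La+\nu)$ differs
from those on the other $M(\La+\nu')$. By symmetrization, $z$ has a
$\g$--invariant representative $\bar z\in T(\g)$, which commutes with $\bo$
in $\bar\U$. For each $\bo$--module $\W$, the formula $u\otimes w\mapsto
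u\bar z\otimes w$ thus defines a $\bar\U$--endomorphism $C$ of $\bar M(\W)$.
It is natural in $\W$ and covers the action of $z$ on $M(\W)$. If $\W$ is
one--dimensional, then so is the top weight space of $\bar M(\W)$. In that
case $C$ is a scalar, equal to the eigenvalue of $z$.

Now take $\W=\C_{\La-\rho}\otimes\V$ and a composition series of this
$\bo$--module. By \ref{3.1} we get a $C$--stable filtration of $\bar
M(\La)\otimes\V$ with quotients $\bar M(\La+\nu')$. So this module is the
direct sum of the generalized eigenspaces of $C$, and one of them maps
isomorphically onto the subquotient $\bar M(\La+\nu)$. The map $\pi$ takes
this decomposition to the one of $M(\La)\otimes\V$ under $z$.
\end{proof}

Call a root $\ga$ \emph{integral for $\La$} if $\pr\La{\ga^\vee}\in\Z$. We
obtain a curved form of Jantzen's translation to the closure of a chamber.

\begin{prop}\label{transl}
Suppose that $\La'-\La$ is an integral weight, and that
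$$
\pr\La{\ga^\vee}\ne0,\qquad \pr\La{\ga^\vee}\pr{\La'}{\ga^\vee}\ge0
$$
for all roots $\ga$ which are integral for $\La$. Let $\be>0$ satisfy
$\pr{\La'}{\be^\vee}\in\Z_{>0}$. If $M(s_\be\La)\to M(\La)$ lifts, then so
does $M(s_\be\La')\to M(\La')$.
\end{prop}
\begin{proof}
Let $\V$ be irreducible with extremal weight $\nu=\La'-\La$. Suppose that
$\La+\nu'=w\La'$ for a weight $\nu'$ of $\V$ and $w\in W$. Then $w\La'-\La'$
lies in the root lattice, so $w$ belongs to the Weyl group of the integral
roots, see \cite[3.4]{Hu}. The integral roots on which $\La$ is positive form
a positive system for which $\La'$ is dominant. Hence $\La'-w\La'$ is a sum
of such roots, and
$$
(\nu',\nu')-(\nu,\nu)=2(\La,\La'-w\La')
$$
is positive unless $w\La'=\La'$. Since $\nu$ is extremal, we get $\nu'=\nu$.

Thus Lemma \ref{proj} applies to $(\La,\nu)$, and by symmetry to
$(s_\be\La,s_\be\nu)$. All three maps in
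$$
M(s_\be\La')\to M(s_\be\La)\otimes\V\to M(\La)\otimes\V\to M(\La')
$$
therefore lift. The middle one is injective and preserves infinitesimal
characters, so the composition is nonzero.
\end{proof}

\section{Curved analogs of standard operators}\label{4}

\subsection{A sketch of the construction}\label{4.1}
The task is to lift the inclusions \eqref{incl}. By Proposition \ref{transl},
it suffices to do so for one weight in each chamber, and we are free to take
this weight generic. By Lemma \ref{proj}, we may also look for the singular
vector in $\bar M(\La)\otimes\V$ for an auxiliary module $\V$.

The Bethe ansatz turns this into a system of equations for the zeros of
certain polynomials $y_i$. These polynomials are minors along a curve in the
Langlands dual group. The delicate point is that no two of them may have a
common zero, for the Bethe vector would have a pole there. The factors of
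$\V$ supply enough parameters to move the curve into general position.

\subsection{Bethe vectors}\label{4.2}
For $k=0,\dots,n$ let $v_k$ be a singular vector of weight $\mu_k$ in some
$\bar\U$--module, and let $z_k\in\C$. Let $t_1,\dots,t_K$ be distinct complex
numbers, different from all $z_k$, and attach a simple root $\al_{i(j)}$ to
each $t_j$. For $I\subset\{1,\dots,K\}$ put
$$
f_I(z)=\sum\frac{f_{i(j_1)}\cdots f_{i(j_p)}}
{(t_{j_1}-t_{j_2})\cdots(t_{j_{p-1}}-t_{j_p})(t_{j_p}-z)},\qquad
f_\emptyset(z)=1,
$$
the sum being over all orderings $(j_1,\dots,j_p)$ of $I$. The \emph{Bethe
vector} is
$$
\sum f_{I_0}(z_0)v_0\otimes\dots\otimes f_{I_n}(z_n)v_n,
$$
summed over all decompositions $\{1,\dots,K\}=I_0\sqcup\dots\sqcup I_n$. The
following facts go back to \cite{SV,RV}. In the appendix we check that they
hold over $\bar\U$.

\begin{lem*}
(1) The Bethe vector is singular if, for all $j$,
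\begin{equation}\label{bethe}
\sum_{k=0}^n\frac{\pr{\mu_k}{\al_{i(j)}^\vee}}{t_j-z_k}
=\sum_{l\ne j}\frac{\pr{\al_{i(l)}}{\al_{i(j)}^\vee}}{t_j-t_l}.
\end{equation}
(2) Substituting $1$ for all $f_i$ in $f_I(z)$ gives $\prod_{j\in
I}(t_j-z)^{-1}$.
\end{lem*}

\subsection{The dual group}\label{4.3}
Let $\check G$ be the simply connected complex group whose Lie algebra has
Cartan subalgebra $\h^*$ and roots the coroots $\ga^\vee$ of $\g$. Write
$\check e_i,\check f_i$ for its Chevalley generators, $\check f_\be$ for a
root vector of $-\be^\vee$, $B$ for the Borel subgroup, and $N,N_-$ for the
two maximal unipotent subgroups. Its fundamental weights are the
$\om_i^\vee$ with $\pr{\al_j}{\om_i^\vee}=\delta_{ij}$. Let $\xi_i$ be a
highest weight vector of the $i$--th fundamental representation, let
$\xi_i^*$ be the corresponding coordinate, and put
$\Delta_i(g)=\pr{\xi_i^*}{g\xi_i}$. We use the identity
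\begin{equation}\label{minor}
\Delta_i(g)\pr{\xi_i^*}{\check e_ig\check f_i\xi_i}
-\pr{\xi_i^*}{\check e_ig\xi_i}\pr{\xi_i^*}{g\check f_i\xi_i}
=\prod_{j\ne i}\Delta_j(g)^{-\pr{\al_j}{\al_i^\vee}}
\end{equation}
of \cite[Theorem 1.17]{FZ}. Indeed, the left side is the matrix coefficient
of the highest weight vector $\xi_i\wedge\check f_i\xi_i$ in the exterior
square. So both sides are invariant under $N_-$ on the left and $N$ on the
right, and they agree on the torus.

\begin{lem*}
There is a non--empty Zariski open set $N^\circ\subset N$ such that for all
$a\in N^\circ$, $\be>0$ and $c\in\C$, at most one of the numbers
$\Delta_i(a\exp(c\check f_\be))$ vanishes.
\end{lem*}
\begin{proof}
Let $Z\subset\check G/B$ be the set where at least two of the $\Delta_i$
vanish. The function $\Delta_i$ vanishes on the cell $N_-wB$ if $s_i$ occurs
in $w$, and it has no zero there otherwise. So $Z$ is a union of
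$N_-$--orbits of codimension at least two.

For $c\ne0$ the point $\exp(c\check f_\be)B$ lies in the $N$--orbit
$Ns_\be B/B$. This orbit is transversal to all $N_-$--orbits, so it meets $Z$
in codimension at least two. Hence $\{a\in N:a\exp(c\check f_\be)B\in Z\}$
has codimension at least two in $N$. For $c=0$ this set is empty. The union
over $c$ and $\be$ is therefore contained in a proper subvariety of $N$.
\end{proof}

\subsection{}\label{4.4}
Let $T_i(x)$ be polynomials of degree at most $d$, one for each simple root.
Call $\La\in\h^*$ \emph{non--resonant} if $\pr\La{\ga^\vee}+k\ne0$ for all
$\ga>0$ and all integers $0\le k\le d\pr\rho{\ga^\vee}$. Consider the
equation
\begin{equation}\label{ode}
x\,a'a^{-1}+\La-\Ad(a)\La=\sum_iT_i(x)\check e_i
\end{equation}
for a curve $a(x)=\exp\bigl(\sum_{\ga>0}Y_\ga(x)\bigr)$ in $N$, where $Y_\ga$
takes values in the root space of $\ga^\vee$.

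The $\ga^\vee$--component of the left side is
$(x\frac{d}{dx}+\pr\La{\ga^\vee})Y_\ga$ plus iterated brackets of terms of
smaller height. By induction on the height, for non--resonant $\La$ there is
a unique polynomial solution with
\begin{equation}\label{deg}
\deg Y_\ga\le d\pr\rho{\ga^\vee}.
\end{equation}
Its coefficients are regular functions of the non--resonant weight $\La$ and
of the coefficients of the $T_i$. In terms of the multivalued curve
$n(x)=x^\La a(x)x^{-\La}$, equation \eqref{ode} reads
\begin{equation}\label{ode2}
n'n^{-1}=\sum_ix^{\pr{\La-\rho}{\al_i^\vee}}T_i(x)\check e_i.
\end{equation}

\begin{lem*}
There are $d\ge1$, polynomials $T_i$ of degree exactly $d$ with $T_i(0)\ne0$,
and a non--empty Zariski open set $O\subset\h^*$ of non--resonant weights
such that $a(1)\in N^\circ$ for all $\La\in O$.
\end{lem*}
\begin{proof}
The weight $\La=\rho$ is non--resonant for every $d$. For this weight, $n$ is
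the solution of $n'n^{-1}=\sum T_i\check e_i$ with $n(0)=1$, and
$a(1)=n(1)$. Let $A_d\subset N$ be the Zariski closure of the set of these
endpoints for $\deg T_i\le d$. The $A_d$ are irreducible and increase with
$d$, so they are eventually equal to some $A$.

The endpoint depends continuously on $T_i\in L^1[0,1]$, and polynomials are
dense in this space. So $A$ contains the endpoints for all step functions
$T_i$, and hence all products of elements $\exp(t\check e_i)$. These exhaust
$N$. For large $d$, a generic choice of the $T_i$ thus gives $a(1)\in N^\circ$
at $\La=\rho$. With these $T_i$ fixed, the condition is Zariski open in
$\La$.
\end{proof}

We fix such $d$, $T_i$ and $O$. Let $\V$ be the tensor product of $d$ copies
of each fundamental representation of $\g$. Its highest weight $d\rho$ has
multiplicity one. The main step is the following

\begin{prop}\label{sing}
Let $\La\in O$ and $\be>0$, and suppose that $m=\pr\La{\be^\vee}$ is a
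positive integer. Then $\bar M(\La)\otimes\V$ contains a singular vector of
weight $s_\be(\La+d\rho)-\rho$ whose image in $M(\La)\otimes\V$ is nonzero.
\end{prop}
\begin{proof}
Put $\La'=\La+d\rho$ and $m'=\pr{\La'}{\be^\vee}$, and write $\be=\sum
b_i\al_i$. For $c\in\C$ let $g(x)=n(x)\exp(c\check f_\be)$, which again solves
\eqref{ode2}. The functions
$$
y_i=\Delta_i(g(x))=\Delta_i\bigl(a(x)\exp(cx^m\check f_\be)\bigr)
=\sum_{k=0}^{b_i}\frac{c^kx^{km}}{k!}\pr{\xi_i^*}{a(x)\check f_\be^k\xi_i}
$$
are polynomials in $x$ and $c$. They equal $1$ if $x=0$ or $c=0$.

\smallskip\noindent
(1) \emph{For $c\ne0$, the degree of $y_i$ in $x$ is $b_im'$.} By
\eqref{deg}, the limit $a_\infty=\lim_{x\to\infty}x^{-d\rho}a(x)x^{d\rho}$
exists in $N$, and the $k$--th summand of $y_i$ has degree at most $km'$. The
coefficient of $x^{b_im'}$ is a nonzero multiple of
$\pr{\xi_i^*}{a_\infty\check f_\be^{b_i}\xi_i}$. Since $\check
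f_\be^{b_i}\xi_i$ is an extremal weight vector, this is a nonzero multiple of
$\Delta_i(a_\infty\dot s_\be)$, where the dot denotes a representative in
$\check G$.

Let $\tau_i\ne0$ be the leading coefficient of $T_i$. The terms of top degree
in \eqref{ode} give
$$
X:=\Ad(a_\infty)\La'=\La'-\sum_i\tau_i\check e_i.
$$
Write $a_\infty\dot s_\be=u\dot wb$ with $u\in N_-$ and $b\in B$. Since
$\Ad(a_\infty\dot s_\be)^{-1}X\in\h^*$, the element $\Ad(u^{-1})X$ lies in
$\Ad(\dot w)\operatorname{Lie}B$. Its components in the simple root spaces
are $-\tau_i\check e_i$, because $u\in N_-$. So $w^{-1}$ takes all simple
roots to positive roots, and $w=1$. Thus $\Delta_i(a_\infty\dot s_\be)\ne0$.

\smallskip\noindent
(2) \emph{The choice of $c$.} The curve $a$ is polynomial and $a(1)\in
N^\circ$, so $a(x)\in N^\circ$ for all but finitely many $x$. Let $S$ consist
of these exceptions, the zeros of all $T_j$, and $0$. For fixed $x\in S$,
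each $y_i$ is a nonzero polynomial in $c$. We can therefore fix $c\ne0$ such
that no $y_i$ vanishes at a point of $S$. By Lemma \ref{4.3}, no two of the
$y_i$ then have a common zero.

\smallskip\noindent
(3) \emph{The Bethe equations.} Put $\tilde y_i=\pr{\xi_i^*}{g(x)\check
f_i\xi_i}$, which is locally holomorphic for $x\neq0$. We have
$\xi_i^*\circ\check e_j=0$ for $j\ne i$, so \eqref{ode2} and \eqref{minor}
imply
$$
y_i\tilde y_i'-y_i'\tilde y_i=Q_i:=
x^{\pr{\La-\rho}{\al_i^\vee}}\,T_i\prod_{j\ne i}y_j^{-\pr{\al_j}{\al_i^\vee}}.
$$
Let $t$ be a zero of $y_i$. By (2) we have $Q_i(t)\ne0$, so the zero is
simple. Evaluating this identity and its derivative at $t$ gives
\begin{equation}\label{log}
y_i''(t)/y_i'(t)=Q_i'(t)/Q_i(t).
\end{equation}
The left side is the sum of $2/(t-t')$ over the other zeros $t'$ of $y_i$.

Let $t_1,\dots,t_K$ be the zeros of all the $y_i$, with $\al_i$ attached to
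those of $y_i$. Put $z_0=0$ and let $v_0$ be the generator of $\bar M(\La)$.
Let the remaining $z_k$ be the zeros of the $T_i$, counted with multiplicity.
To each zero of $T_i$ assign the highest weight vector of one of the $d$
factors of $\V$ of highest weight $\om_i$. With these data, \eqref{log} is
exactly \eqref{bethe}. So the Bethe vector is singular, and by (1) its weight
is $\La-\rho+d\rho-m'\be=s_\be\La'-\rho$.

\smallskip\noindent
(4) \emph{Non--vanishing.} As a vector space, $M(\La)$ is the enveloping
algebra of the negative nilpotent subalgebra of $\g$. This algebra has a
character sending all $f_i$ to $1$. Tensor it with the highest weight
coordinate on $\V$. By Lemma \ref{4.2}(2), the resulting functional takes the
value $\prod_jt_j^{-1}\ne0$ on the image of the Bethe vector.
\end{proof}

\begin{thm}\label{borel}
Every homomorphism between two Verma modules lifts to the semi--holonomic
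Verma modules.
\end{thm}
\begin{proof}
By \ref{2.2} it suffices to treat $M(s_\be\La_0)\to M(\La_0)$ with $\be>0$
and $\pr{\La_0}{\be^\vee}\in\Z_{>0}$. Among the roots which are integral for
$\La_0$, choose a positive system on which $\La_0$ is non--negative. It
contains $\be$. The integral weights $\eta$ which are strictly positive on
this system are the lattice points of a non--empty open cone, so they are
Zariski dense in $\h^*$.

Put $\La=\La_0+\eta-d\rho$. By density we can choose $\eta$ such that $\La\in
O$, and such that $\La+\nu'\notin W(\La+d\rho)$ for all weights $\nu'\ne
d\rho$ of $\V$. The second condition only removes finitely many proper affine
subspaces. Since $\pr{\La+d\rho}{\be^\vee}$ is a positive integer and $\La$
is non--resonant, $\pr\La{\be^\vee}$ is a positive integer too.

Take the singular vector from Proposition \ref{sing}. Its image in
$M(\La)\otimes\V$ has the infinitesimal character of $\La+d\rho=\La_0+\eta$,
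so it lies in the summand $M(\La_0+\eta)$. Applying the lifted projection
from Lemma \ref{proj}, we get a singular vector in $\bar M(\La_0+\eta)$ with
nonzero image. So $M(s_\be(\La_0+\eta))\to M(\La_0+\eta)$ lifts, and
Proposition \ref{transl} finishes the proof.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a real or complex semisimple Lie group, $P\subset G$ a parabolic
subgroup, and $\E$, $\F$ completely reducible $P$--modules. Then every
standard invariant operator $\Ga(E)\to\Ga(F)$ on $G/P$ has a strongly
invariant curved analog, defined on all parabolic geometries of type $(G,P)$.
\end{thm}
\begin{proof}
We first lift a standard homomorphism $M_\p(\La')\to M_\p(\La)$ of complex
modules. Since $\bar\U_\p$ is a quotient of $\bar\U_\bo$, there is a map
$\bar M(\La)\to\bar M_\p(\La)$ which covers $M(\La)\to M_\p(\La)$. Apply it
to the singular vector of weight $\La'-\rho$ given by Theorem \ref{borel}.
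The result is a singular vector in $\bar M_\p(\La)$, and this module is a sum
of finite dimensional $\g_0$--modules. If the vector is nonzero, it therefore
generates an irreducible $\g_0$--module of highest weight $\La'-\rho$ which
is annihilated by $\p_+$. This gives the required lift.

Consequently, the homomorphism $\varphi$ of a standard operator lies in the
image of
$$
\pi:\Hom_\p(\F^*,\bar M_\p(\E^*))\to\Hom_\p(\F^*,M_\p(\E^*)).
$$
For real modules this follows by taking real parts. The map $\pi$ is
$G_0$--equivariant. The $G_0$--module $\g_-$ is completely reducible, because
$\g_0$ acts completely reducibly and $\Ad(G_0)$ has finitely many components.
By Chevalley's theorem on tensor products in characteristic zero, so is
$\F\otimes T(\g_-)\otimes\E^*$, which contains the domain of $\pi$. Hence the
$G_0$--invariant element $\varphi$ has a $G_0$--invariant preimage. As
$P=G_0\exp(\p_+)$, this preimage is a $P$--homomorphism, and \ref{3.1}
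applies.
\end{proof}

\subsection{Remark}\label{4.8}
For irreducible $\E$ and $\F$, a lift has the same homogeneity under the
grading element as the original operator. On regular geometries the two thus
have the same weighted principal symbol, which is the usual symbol in the
$|1|$--graded case. In contrast to the operators of \cite{CSS}, our lifts
depend on choices, and we do not single out a preferred one.

\section{Non--standard operators}\label{5}

\subsection{}\label{5.1}
In this section $\g$ is real and $|1|$--graded with simple complexification.
We exclude the gradings of projective type. Normal parabolic geometries are
then equivalent to first order $G_0$--structures, i.e.\ to principal
$G_0$--bundles with a soldering form $\theta$, see \cite[2.10]{CSS}. For the
model the bundle is $G/P_+\to G/P$.

To make the negative result as strong as possible, we ask a curved analog to
exist only on normal geometries. So it is a family of linear differential
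operators $D_\theta$ which commutes with local isomorphisms of
$G_0$--structures and has coefficients depending smoothly on a finite jet of
$\theta$. This includes the strongly invariant operators. In conformal
geometry it includes all invariant operators given by polynomial formulae in
the Levi--Civita connection and its curvature, as in \cite{GH}.

Let $\V$ now be any complex $G$--module which is irreducible under $\g$. Let
$\mathbb H^k_\V$ be the modules in its BGG resolution and $H^k_\V$ the
associated bundles on $G/P$. Thus $\mathbb H^0_\V=\V/\p_+\V$, and we write
$\Pi:\V\to\mathbb H^0_\V$ for the projection. Let
$D^\V:\Ga(H^0_\V)\to\Ga(H^1_\V)$ be the first BGG operator. On $G/P$, the
twisted de~Rham complex is $\Omega^*(G/P)\otimes\V$ with differential
$d_\V=d\otimes\id$. By \cite[4.8, 4.11]{CSS} there are invariant splitting
operators $L$ with
\begin{equation}\label{split}
\Pi\circ L=\id,\qquad d_\V\circ L=L\circ D^\V .
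\end{equation}

Like \cite{GH}, we find the obstruction in the first variation at the flat
structure. However, we only need variations by diffeomorphisms.

\begin{prop}\label{fact}
Let $\F$ be a complex $P$--module which is irreducible under $\g_0$ and not
$\g_0$--isomorphic to $\mathbb H^0_\V$. Let $D:\Ga(H^0_\V)\to\Ga(F)$ be an
invariant operator on $G/P$. Suppose that $\g$ acts non--trivially on $\V$
and that $D$ has a curved analog. Then $D=D'\circ D^\V$ for an invariant
differential operator $D':\Ga(H^1_\V)\to\Ga(F)$.
\end{prop}
\begin{proof}
We view sections as $G_0$--equivariant functions on $G/P_+$. A vector valued
one--form $A$ on $G/P$ is a horizontal equivariant $\g_{-1}$--valued form on
$G/P_+$. Locally, $\theta+tA$ is a soldering form for small $t$, and we put
$$
\mathcal B(A,s)=\tfrac{d}{dt}\big|_{t=0}D_{\theta+tA}\,s .
$$
This is a bilinear differential operator. It is $G$--invariant by naturality.
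If $\zeta$ is a $G_0$--invariant vector field on $G/P_+$, then
differentiating the naturality condition along its flow gives
\begin{equation}\label{var}
\zeta\cdot(Ds)=\mathcal B(\mathcal L_\zeta\theta,s)+D(\zeta\cdot s).
\end{equation}

For $v\in\V$ consider the section $s_v(gP_+)=\Pi(g^{-1}v)$. The value of
$Ds_v$ at the origin defines a $P$--homomorphism $\V\to\F$. It factors
through $\mathbb H^0_\V$, so it is zero. By invariance, $Ds_v=0$ for all $v$.

For $X\in\g$ let $R_X$ be the generator of the left action on $G/P_+$, and
let $\underline X$ be its projection to $G/P$. We have $\mathcal
L_{R_X}\theta=0$ and $R_X\cdot s_v=-s_{Xv}$. For a real function $f$ on $G/P$
and $\zeta=fR_X$, we get $\mathcal L_\zeta\theta=df\otimes\underline X$. With
$s=s_v$, equation \eqref{var} becomes
$$
D(fs_{Xv})=\mathcal B(df\otimes\underline X,s_v).
$$

Let $X_a$ and $X^a$ be dual bases of $\g$ for the Killing form. Since $\V$ is
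non--trivial, $\sum X_aX^a$ acts on it by a scalar $\kappa\ne0$. Define an
invariant differential operator $\mathcal B':\Omega^1(G/P)\otimes\V\to\Ga(F)$
by
$$
\mathcal B'(\sigma\otimes v)=\kappa^{-1}\sum_a
\mathcal B(\sigma\otimes\underline{X_a},s_{X^av}).
$$
Then $D(fs_v)=\mathcal B'(df\otimes v)$, which means that $D\circ\Pi=\mathcal
B'\circ d_\V$. By \eqref{split} we obtain $D=\mathcal B'\circ L\circ D^\V$.
\end{proof}

\subsection{}\label{5.3}
It remains to rule out such factorizations, and this is a question on the
flat model. Let $\La-\rho$ be the highest weight of $\V^*$ and let $\al$ be
the simple root of degree one. It has coefficient one in the highest root, so
it is long. Let $W_0$ be the Weyl group of $\g_0$, and let $W^\p$ be the set
of $w\in W$ for which $w\La$ is $\g_0$--dominant. This is a set of
representatives for $W_0\backslash W$. The generalized Verma modules with the
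infinitesimal character of $\La$ are the $M_\p(w\La)$ with $w\in W^\p$. By
Kostant's theorem, $D^\V$ corresponds to $M_\p(s_\al\La)\to M_\p(\La)$.

For a simple root $\tau$ let $\T_\tau$ be the translation functor from $\La$
to the wall of $\tau$, and let $\T^*_\tau$ be its adjoint. Both are exact. We
recall from \cite[Chapter 7]{Hu} that $\T_\tau L(w\La)\ne0$ if $w\tau<0$.
Moreover, $\T_\tau M(w\La)=\T_\tau M(ws_\tau\La)$, and the character of
$\T^*_\tau\T_\tau M(w\La)$ is the sum of those of $M(w\La)$ and
$M(ws_\tau\La)$. The character of $M_\p(w\La)$ is the alternating sum of
those of the $M(uw\La)$ with $u\in W_0$. For $w\in W^\p$ this has two
consequences:
\begin{enumerate}
\item[(a)] If $w\tau$ has degree zero, then $\T_\tau M_\p(w\La)=0$.
\item[(b)] If $w\tau$ has degree one, then $M_\p(w\La)$ embeds into
$\T^*_\tau\T_\tau M_\p(w\La)$.
\end{enumerate}
For (b), note that the latter module has a filtration with quotients
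$M_\p(w\La)$ and $M_\p(ws_\tau\La)$. The one with the larger eigenvalue of
the grading element occurs as a submodule.

\begin{lem*}
Let $y\in W^\p\setminus\{1,s_\al\}$. If there is a nonzero homomorphism
$M_\p(y\La)\to M_\p(\La)$, then every homomorphism $M_\p(y\La)\to
M_\p(s_\al\La)$ vanishes.
\end{lem*}
\begin{proof}
By assumption, $L(y\La)$ is a subquotient of $M_\p(\La)$. For simple
$\tau\ne\al$, it is thus annihilated by $\T_\tau$, by (a). Hence $y\tau>0$.
Let $H_0$ be the grading element and $H=y^{-1}H_0$. Then $\tau(H)$ is the
degree of $y\tau$, so $\tau(H)\in\{0,1\}$ for $\tau\ne\al$. Since $y\notin
W_0$, the element $H$ is not dominant, and so $\al(H)=-1$.

Since $\al$ is long, $s_\al\tau=\tau+\al$ for each neighbor $\tau$ of $\al$
in the Dynkin diagram. If $\tau(H)=1$ for all these neighbors, then $s_\al H$
is dominant and hence equal to $H_0$. This gives $y=s_\al$, which is
excluded. So there is a neighbor $\tau$ for which $y\tau$ has degree zero,
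while $s_\al\tau$ has degree one. By (b), adjointness and (a), the space
$\Hom(M_\p(y\La),M_\p(s_\al\La))$ embeds into
$$
\Hom\bigl(\T_\tau M_\p(y\La),\T_\tau M_\p(s_\al\La)\bigr)=0.\qedhere
$$
\end{proof}

\begin{thm}\label{non}
Let $\g$ and $\V$ be as in \ref{5.1}. Let $\F$ be a complex $P$--module which
is irreducible under $\g_0$ and is $\g_0$--isomorphic to neither $\mathbb
H^0_\V$ nor $\mathbb H^1_\V$. Let $D:\Ga(H^0_\V)\to\Ga(F)$ be a nonzero
invariant operator on $G/P$.\newline
(1) If $\g$ acts non--trivially on $\V$, then $D$ has no curved analog, even
on normal geometries.\newline
(2) For arbitrary $\V$, the operator $D$ has no strongly invariant curved
analog.
\end{thm}
\begin{proof}
The operator corresponds to a nonzero homomorphism $\varphi:M_\p(y\La)\to
M_\p(\La)$ with $y\ne1,s_\al$. By Lemma \ref{5.3}, $\varphi$ does not factor
through $M_\p(s_\al\La)$. So (1) follows from Proposition \ref{fact}.

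For (2), only the trivial module remains, for which $\La=\rho$. The map
$$
\bar M_\p(\g/\p)\to\bar M_\p(\C),\qquad u\otimes(X+\p)\mapsto uX\otimes1,
$$
is an isomorphism onto the part of positive degree of $\bar
M_\p(\C)=T(\g_{-1})$. A lift of $\varphi$ takes values in this part. So
$\varphi$ would factor through $M_\p(\g/\p)=M_\p(s_\al\rho)$, a
contradiction.
\end{proof}

\section{Examples}\label{6}

\subsection{Borel geometries}\label{6.1}
Suppose that the complexification of $\p$ is a Borel subalgebra. Then all
invariant operators between completely reducible bundles are standard, so by
Theorem \ref{main} \emph{all of them have strongly invariant curved analogs}.
For three dimensional CR structures compare \cite{GG}.

In general, each positive root $\be$, each $m\in\Z_{>0}$ and each $\La$ with
$\pr\La{\be^\vee}=m$ give an operator of weighted order
$m\operatorname{ht}(\be)$ between line bundles, provided that these bundles
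exist for the chosen group. If $\be$ is not simple, then for generic such
$\La$ no simple root is integral. These operators occur neither in a BGG
sequence nor in a relative BGG sequence.

\subsection{Conformal structures}\label{6.2}
Let $G$ be the identity component of $\operatorname{Spin}(p+1,q+1)$, with
$n=p+q\ge3$. For even $n$, each irreducible $\V$ has a non--standard
\emph{long operator} $\Ga(H^0_\V)\to\Ga(H^n_\V)$. The order of an invariant
operator between irreducible bundles is determined by the weights, so such an
operator is determined by its symbol. Hence a natural conformally invariant
operator with the same symbol is a curved analog in our sense.

\begin{thm}\label{conf}
Let $D$ be a nonzero invariant operator between irreducible complex bundles
on the model of conformal geometry of dimension $n\ge3$ and any signature.
Then $D$ fails to have a curved analog on conformal spin manifolds if and
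only if $n$ is even and $D$ is the long operator of a non--trivial
representation.
\end{thm}
\begin{proof}
All operators other than the long ones have curved analogs by \cite{ES}. The
long operator of the trivial representation is $\Delta^{n/2}$, which has one
by \cite{GJMS}. Theorem \ref{non}(1) applies to the remaining long
operators.
\end{proof}

The trace--free symmetric powers of the standard representation give back the
theorem of \cite{Gr,GH}. The Cartan products of these with a spin
representation show that, for even $n$, the odd powers of the Dirac operator
of order greater than $n$ have no curved analogs. The adjoint representation
gives the same conclusion for the operator of order $n+2$ on vector fields.

\subsection{Almost Grassmannian structures}\label{6.4}
On the Grassmannian of three--planes in $\mathbb R^6$ there are
non--standard operators of orders four and nine acting on functions, see
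\cite{SS}. By Theorem \ref{non}, neither has a strongly invariant curved
analog. Their translates to any non--trivial $\V$ have no curved analog at
all. For the two operators on functions, our argument leaves open whether
there are curved analogs which are not strongly invariant.

\appendix
\section{Bethe vectors without Serre relations}\label{A}

\subsection{}
We prove Lemma \ref{4.2}. The only relations used are
$[e_i,f_j]=\delta_{ij}\al_i^\vee$ and those involving $\h$, and these hold in
$\bar\U$.

Fix $j\in I$ and an ordering $(l_1,\dots,l_p)$ of $I\setminus\{j\}$, and put
$t_{l_{p+1}}=z$. Inserting $j$ at position $q\in\{1,\dots,p+1\}$ multiplies
the coefficient of this ordering by
$$
r_q=\frac1{t_j-t_{l_q}}-\frac1{t_j-t_{l_{q-1}}},
$$
where the second term is omitted for $q=1$. Hence
$r_1+\dots+r_q=(t_j-t_{l_q})^{-1}$. For $q=p+1$ this proves part (2) by
induction on $|I|$.

Let $v$ be singular of weight $\mu$. Applying $e_i$ to a monomial in
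$f_I(z)v$ gives one term for each $j\in I$ with $i(j)=i$. If $j$ stands at
position $q$, its factor $f_i$ is replaced by the scalar
$\pr{\mu-\sum_{q\le q'\le p}\al_{i(l_{q'})}}{\al_i^\vee}$. Multiplying by
$r_q$ and summing over $q$, we get
$$
e_if_I(z)v=\sum_{j\in I,\ i(j)=i}\Bigl(\frac{\pr\mu{\al_i^\vee}}{t_j-z}
-\sum_{l\in I\setminus\{j\}}\frac{\pr{\al_{i(l)}}{\al_i^\vee}}{t_j-t_l}\Bigr)
f_{I\setminus\{j\}}(z)v .
$$
Now apply $e_i$ to the Bethe vector. Collect the terms belonging to a fixed
$j$ and a fixed decomposition of $\{1,\dots,K\}\setminus\{j\}$. Their
coefficients, one from each tensor factor, add up to the difference of the
two sides of \eqref{bethe}. This proves part (1).

\end{document}
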